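\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sp}{\mathrm S^{d-1}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tp}{^{\mathsf T}}

\title[The Lyapunov spectrum of the Lorentz gas]{The Lyapunov spectrum of the periodic Lorentz gas and a related problem for random scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The collision map of the periodic Lorentz gas in dimension $d$ has $d-1$ positive Lyapunov exponents. For small scatterers they are known to agree up to a bounded error, and it is an old question whether they are equal. We show that, for every $d\geq3$ and every lattice of covolume one, the $k$th exponent is $d\log(1/\rho)+\kappa_k+o(1)$ as the radius $\rho$ tends to zero, with universal constants $\kappa_1>\dots>\kappa_{d-1}$. The Lyapunov spectrum is therefore simple for all small $\rho$. The same argument proves the formulas predicted by kinetic theory for the mean exponents in the case of Poisson distributed scatterers.
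\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The periodic Lorentz gas}

Let $\cL\subset\R^d$ be a lattice of covolume one. Place a ball of radius $\rho$ at each point of $\cL$, and let a particle move between the balls with unit speed and specular reflection. The instability of this motion is measured by the Lyapunov exponents of the collision map $T$. Modulo $\cL$, the map $T$ acts on a space of dimension $2d-2$ and preserves a smooth probability measure $\nu$. This measure is ergodic \cite{SC}, \cite{BCST}. The exponents are thus constant almost everywhere, and they have the form $\pm\chi_1,\dots,\pm\chi_{d-1}$ with
\begin{equation}
\chi_1\geq\chi_2\geq\dots\geq\chi_{d-1}>0 .
\end{equation}

The behaviour of the exponents for small $\rho$ was studied numerically by Friedman, Oono and Kubo \cite{FOK} and, in higher dimensions, by Bouchaud and Le Doussal \cite{BL}. Chernov found the leading term of their sum \cite{C91}, and later showed \cite{C97} that
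\begin{equation}\label{chernov}
\chi_k=d\log(1/\rho)+O(1)\qquad(1\leq k\leq d-1).
\end{equation}
In dimension two, where there is only one positive exponent, Boca and Zaharescu \cite{BZ} proved for the square lattice that the error term converges.

For $d\geq3$ there is the more basic question whether the $\chi_k$ are different at all. The symmetry of the sphere and the numerical work \cite{BL} suggested that they might be equal; see Chernov's discussion of this problem in \cite{C97}, \cite{C00}. For randomly placed scatterers, on the other hand, kinetic theory \cite{LBD} and simulations \cite{DP} give distinct values. The closest rigorous results we know are those of Al Dowais and Stoyanov \cite{AS1}, \cite{AS2}, who prove $\chi_1>\chi_2$ for certain open billiards. They do not apply to the Lorentz gas with its Liouville measure. We settle the question for small scatterers.

\begin{thm}\label{main}
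Let $d\geq3$. There are constants $\kappa_1>\kappa_2>\dots>\kappa_{d-1}$, depending only on $d$, such that for every lattice $\cL$ of covolume one
\begin{equation}
\chi_k=d\log(1/\rho)+\kappa_k+o(1)\qquad(\rho\to0,\quad 1\leq k\leq d-1).
\end{equation}
For $d=3$ we have $\kappa_1-\kappa_2\geq\frac14(2\log2-1)$.
\end{thm}

\begin{cor}
For every $d\geq3$ and every $\cL$ there is $\rho_0>0$ such that, for $\rho<\rho_0$, all $2d-2$ Lyapunov exponents of the collision map are distinct.
\end{cor}

The exponents of the flow are obtained on division by the mean free path, so the nonzero ones are distinct too. We do not compute $\rho_0$, and we make no claim about larger radii.

The proof rests on the idea of Marklof and Str\"ombergsson \cite{MS1}. The long thin cylinder swept out in a free flight is mapped to a fixed cylinder, and the image of $\cL$ equidistributes in the space of lattices as the direction of flight varies. In \cite{MS2} this leads to a Markov chain that describes any \emph{fixed} number of collisions as $\rho\to0$. A Lyapunov exponent requires the limits in the opposite order. Convergence over a fixed number of collisions bounds $\chi_1+\dots+\chi_k$ only from above, which cannot produce a gap, and exponents can indeed collapse under small perturbations \cite{Bochi}. Our main task is to prove that the Markov property holds uniformly in the number of previous collisions, jointly with a tangent subspace that has been transported through all of them.

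\subsection{Random scatterers}

Now let the centres form a Poisson process of intensity one, with overlaps allowed. Some orbits are then trapped, so we consider the mean exponents. Let $\cB$ be the open unit ball in $\R^{d-1}$, $\sigma$ its volume, and $\lambda$ the uniform probability measure on $\cB$. Put $c(w)=\sqrt{1-|w|^2}$, and define $\gamma_1^*,\dots,\gamma_{d-1}^*$ by
\begin{equation}\label{gammastar}
\gamma_1^*+\dots+\gamma_k^*=\frac12\int_\cB\log\Bigl(c^{2k}+c^{2k-4}(1+c^2)|w^{(k)}|^2\Bigr)\,d\lambda(w),
\end{equation}
where $w^{(k)}$ consists of the first $k$ coordinates of $w$.

\begin{thm}\label{poisson}
Let $d\geq2$. For Poisson distributed scatterers, as $\rho\to0$,
\begin{equation}
\int\chi_k\,d\nu=\log\frac{2}{\sigma\rho^d}-C_{\mathrm E}+\gamma_k^*+o(1),
\end{equation}
where $C_{\mathrm E}$ is Euler's constant. Moreover $\gamma_1^*>\dots>\gamma_{d-1}^*$.
\end{thm}

For $d=2$ we have $\gamma_1^*=1-\log2$, and for $d=3$ we have $\gamma_1^*=-\gamma_2^*=\log2-\frac12$. These values were derived from kinetic theory by van Beijeren and Dorfman \cite{BD} and by Latz, van Beijeren and Dorfman \cite{LBD}. De Wijn and van Beijeren \cite{WB} extended the calculation to all dimensions. What Theorem \ref{poisson} adds is a proof from the deterministic dynamics.

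\subsection{Outline of the paper}

Section \ref{secLimit} states a common form of the two theorems and identifies the constants. Section \ref{secEqui} contains the equidistribution results. In Section \ref{secFronts} we decompose the wave front issuing from a point into pieces on which the whole past is almost constant. This follows Sinai's construction of unstable manifolds \cite{Sinai}, with estimates that are uniform in $\rho$. It also controls tangent subspaces, because the expansion at a collision is far larger than its anisotropy; this is the bunching mechanism of \cite{BGV}. Section \ref{secConst} shows that the limiting constants are distinct, and Section \ref{secProofs} completes the proofs.

\section{The limiting exponents}\label{secLimit}

\subsection{Basic set-up}

We treat the periodic model ($d\geq3$) and the Poisson model ($d\geq2$) together. Vectors are columns, $\rho$ is small, and implied constants may depend on $d$ and $\cL$.

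A collision is a triple $x=(\cC,\omega,v)$. The scatterer being hit is centred at the origin, and $\cC$ is the set of the other centres. The point of impact $\rho\omega$ must lie outside the other scatterers. The outgoing velocity $v$ satisfies $c:=v\cdot\omega>0$. Let $\PP$ be the law of $\cC$: either $\cC=\cL\setminus\{0\}$, or $\cC$ is a Poisson process of intensity one. The map $T$ follows the particle for the free path length $\tau$ to the next collision, and then moves the origin to the new centre. It is invertible almost everywhere and preserves the probability measure
\begin{equation}
d\nu=\mathrm{const}\cdot c\;d\PP(\cC)\,d\omega\,dv .
\end{equation}
This is Liouville's theorem, combined in the Poisson model with translation invariance. The exponents $\chi_k(x)$ are those of the derivative of $T$ in $(\omega,v)$.

The condition on $\rho\omega$ fails with probability $O(\rho^d)$, and this probability does not depend on $(\omega,v)$. Thus $v$ is uniform on $\Sp$, and given $v$ the projection of $\omega$ to $v^\perp$ is uniform in the unit ball. Likewise, given $(\cC,\omega)$, the projection of $v$ to $\omega^\perp$ is uniform in the unit ball.

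\begin{lem}\label{basic}
Uniformly in $\rho$, $t>0$ and $0<\epsilon\leq1$:
\begin{enumerate}
\item[(i)] $\nu(c\leq t)\ll t^2$;
\item[(ii)] $\nu(\rho^{d-1}\tau\leq t)\ll t$ and $\int\rho^{d-1}\tau\,d\nu\ll1$;
\item[(iii)] the probability that a flight comes within distance $\rho(1+\epsilon)$ of a centre, other than those of the two scatterers it connects, is $O(\epsilon)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $c$ is distributed as $c(w)$ under $\lambda$.

Consider the periodic model. To hit the ball at $m\in\cL\setminus\{0\}$, the velocity must be within $O(\rho/|m|)$ of $m/|m|$. Summing $(\rho/|m|)^{d-1}$ over $|m|\leq2t\rho^{1-d}$ gives the first bound in (ii). The second follows from the mean free path formula $\int\tau\,d\nu\leq(\sigma\rho^{d-1})^{-1}$. A flight as in (iii) passes a centre with impact parameter between $\rho$ and $\rho(1+\epsilon)$. The Liouville flux of such passages is $(1+\epsilon)^{d-1}-1$ times the flux of collisions, which proves (iii).

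In the Poisson model $\rho^{d-1}\tau$ is exponential with mean $1/\sigma$. Given the flight, the remaining centres form a Poisson process outside its $\rho$-neighbourhood. The shell in (iii) has volume $O(\epsilon\rho^{d-1}(\tau+\rho))$, whose mean is $O(\epsilon)$.
\end{proof}

\subsection{A Markov chain of impact parameters}

In the periodic model, let $Y$ be the set of nonzero points of a Haar-random lattice of covolume one. In the Poisson model, let $Y$ be a Poisson process of intensity one. For $z\in\cB$ let
\begin{equation}
\bigl(\xi(z),\,z+w(z)\bigr)
\end{equation}
be the point of $Y$ in the cylinder $\R_{>0}\times(z+\cB)$ with the smallest first coordinate. It exists and is unique almost surely. For lattices, existence follows from Minkowski's theorem applied to $\R\times(1-|z|)\cB$. Uniqueness follows because, by Siegel's mean value formula \cite{Siegel}, $Y$ almost surely misses any given null set, in particular the hyperplane $\{0\}\times\R^{d-1}$.

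Let $P(z,\cdot)$ be the law of $w(z)$. In the periodic model this is the transition kernel of \cite{MS1}, \cite{MS2}, integrated over the path length. In the Poisson model $P(z,\cdot)=\lambda$. In both cases $P$ is equivariant under the orthogonal group $\mathrm O(d-1)$.

Define the matrices
\begin{equation}\label{Sdef}
S(w)=c(w)\,I+\frac{ww\tp}{c(w)} .
\end{equation}
The eigenvalues are $1/c(w)$ in the direction of $w$, and $c(w)$ on $w^\perp$. For a matrix $g$ and a subspace $V$, let $J(g,V)$ be the factor by which $g$ expands volume in $V$. Let $\Gr_k$ be the space of $k$-dimensional subspaces of $\R^{d-1}$.

\begin{prop}\label{constants}
Let $W_1,W_2,\dots$ be the Markov chain with kernel $P$ and initial law $\lambda$. For $V\in\Gr_k$ the limit
\begin{equation}\label{gammadef}
\gamma_1+\dots+\gamma_k:=\lim_{n\to\infty}\frac1n\,\E\log J\bigl(S(W_n)\cdots S(W_1),V\bigr)
\end{equation}
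exists and does not depend on $V$. In the Poisson model $\gamma_k=\gamma_k^*$. In the periodic model
\begin{equation}\label{gap}
\gamma_k-\gamma_{k+1}\geq\tfrac14(\gamma_k^*-\gamma_{k+1}^*)>0\qquad(1\leq k\leq d-2).
\end{equation}
\end{prop}

\begin{thm}\label{general}
In both models, as $\rho\to0$,
\begin{equation}
\int\chi_k\,d\nu=d\log(1/\rho)+\log2+\int_\cB\E\log\xi(z)\,d\lambda(z)+\gamma_k+o(1).
\end{equation}
\end{thm}

Proposition \ref{constants} is proved in Section \ref{secConst}, and Theorem \ref{general} in Section \ref{secProofs}.

\section{Equidistribution of free flights}\label{secEqui}

\subsection{Spherical averages}

A \emph{frame} on an open set $U\subset\Sp$ is a smooth map $K:U\to\mathrm{SO}(d)$ with $K(v)v=e_1$. It identifies $v^\perp$ with $\R^{d-1}$. Put
\begin{equation}
D_\rho=\operatorname{diag}(\rho^{d-1},\rho^{-1},\dots,\rho^{-1}),\qquad Y_\rho(v)=D_\rho K(v)\cC .
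\end{equation}

\begin{thm}[{\cite[Corollary 5.9]{MS1}}]\label{MS}
Let $K$ be a frame on $U$, and let $v$ be uniformly distributed in $U$. As $\rho\to0$, the lattice $D_\rho K(v)\cL$ converges in distribution to a Haar-random lattice of covolume one.
\end{thm}

For $v\in U$ and $z\in\cB$, consider the ray that leaves the point $\rho K(v)^{-1}(c(z),z)$ in the direction $v$. Let $\tau$ be its free path length. Let $\rho w\in\R^{d-1}$ be the position, transverse to the ray and in the frame $K(v)$, of the centre of the scatterer that it hits. We set
\[
\pi_\rho(v,z)=(\rho^{d-1}\tau,w).
\]
If the starting point is covered by another scatterer, or nothing is hit, we give $\pi_\rho$ an arbitrary fixed value. We need a version of the limit law of \cite{MS1} in which $z$ may depend on $v$ in an arbitrary way, provided it stays near one point.

\begin{prop}\label{equi}
Let $z\in\cB$ and $\theta>0$, and let $h:\R_{>0}\times\cB\to[-1,1]$ be uniformly continuous. There is $\epsilon>0$ with the following property. For every open set $U$ with a frame, with $\PP$-probability tending to one as $\rho\to0$,
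\begin{equation}\label{equieq}
\biggl|\frac1{|U|}\int_Uh\bigl(\pi_\rho(v,z'(v))\bigr)\,dv-\E\,h(\xi(z),w(z))\biggr|\leq4\theta
\end{equation}
holds simultaneously for all measurable $z':U\to\cB$ with $|z'-z|\leq\epsilon$.
\end{prop}

\begin{proof}
Call a locally finite set \emph{$\epsilon$-stable} if it has a point $(\xi,z+w)$ with $\epsilon<\xi<1/\epsilon$ and $|w|<1-\epsilon$, and no other point in
\[
[-\epsilon,\xi+\epsilon]\times\bigl(z+(1+\epsilon)\overline\cB\bigr).
\]
Almost surely $Y$ misses the boundary of $\R_{>0}\times(z+\cB)$ and has no two points with the same first coordinate. It is therefore $\epsilon$-stable for all small $\epsilon$. Choose $\epsilon$ so that $Y$ is $\epsilon$-stable with probability at least $1-\theta$, and so that $h$ varies by at most $\theta$ over distances up to $2\epsilon$. Define $F_\pm=1\pm h(\xi,w)$ on $\epsilon$-stable sets, and $F_\pm=0$ on all others.

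We claim that, with probability tending to one,
\begin{equation}\label{lsc}
\frac1{|U|}\int_UF_\pm(Y_\rho(v))\,dv\geq\E F_\pm(Y)-\theta .
\end{equation}
In the space of lattices, $\epsilon$-stability is an open condition, and $F_\pm$ is lower semicontinuous. So in the periodic model \eqref{lsc} follows from Theorem \ref{MS}. In the Poisson model, $Y_\rho(v)$ has the law of $Y$, and $F_\pm(Y_\rho(v))$ depends only on the points of $\cC$ in a tube of width $O(\rho)$ about $\R v$. For $v'\neq\pm v$ the volume common to the two tubes tends to zero, and hence so does the covariance. The variance of the left side of \eqref{lsc} thus tends to zero, which proves the claim.

The map $D_\rho K(v)$ turns the scatterers into ellipsoids with semi-axes $\rho^d,1,\dots,1$. It turns the ray into the ray from $(\rho^dc(z'),z')$ in the direction $e_1$. If $Y_\rho(v)$ is $\epsilon$-stable, $|z'-z|\leq\epsilon$ and $\rho$ is small, this ray first hits the ellipsoid at $(\xi,z+w)$. Hence $\pi_\rho(v,z')=(\xi+O(\rho^d),w+z-z')$. It follows that, for every $v$,
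\[
1\pm h(\pi_\rho(v,z'))\geq F_\pm(Y_\rho(v))-\theta .
\]
Since $\E F_\pm(Y)\geq1\pm\E h(\xi(z),w(z))-2\theta$, the two choices of sign in \eqref{lsc} give \eqref{equieq}.
\end{proof}

\begin{cor}\label{onestep}
The measure $P(z,\cdot)$ depends weakly continuously on $z$, and $\lambda P=\lambda$. Furthermore
\begin{equation}\label{logtau}
\lim_{\rho\to0}\int\log(\rho^{d-1}\tau)\,d\nu=\int_\cB\E\log\xi(z)\,d\lambda(z).
\end{equation}
\end{cor}

\begin{proof}
If $Y$ is $\epsilon$-stable at $z$ and $|z'-z|\leq\epsilon$, then $w(z')=w(z)+z-z'$. This gives the continuity.

Take for $U$ the sphere minus a point. Under $\nu$, up to $O(\rho^d)$ in total variation, $\cC$, $v$ and the exit parameter $z$ are independent, and $z$ has law $\lambda$. Apply Proposition \ref{equi} with $z'=z$ and integrate over $z$. We find that $(\rho^{d-1}\tau,w)$ converges in law to $(\xi(z),w(z))$ with $z$ distributed by $\lambda$. Lemma \ref{basic}(ii) makes $\log(\rho^{d-1}\tau)$ uniformly integrable, and \eqref{logtau} follows. By the invariance of $\nu$, $|w|$ has the same law as $|z|$. As $\lambda P$ is rotation invariant, it equals $\lambda$.
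\end{proof}

\subsection{A lower bound for the kernel}

A uniform positive lower bound for the periodic kernel is known from \cite{MS4} and was used in \cite{MT}. The following short argument gives a convenient constant.

\begin{lem}\label{doeblin}
For every $z\in\cB$ we have $P(z,\cdot)\geq\frac12\lambda$.
\end{lem}

\begin{proof}
Only the periodic model needs proof. For $d\geq3$, the formulas of Siegel \cite{Siegel} and Rogers \cite[Theorem 5]{Rogers} state that, for nonnegative measurable $F$ and $G$,
\[
\E\sum_aF(a)=\frac1{\zeta(d)}\int F,\qquad \E\sum_{b\neq\pm a}G(a,b)=\frac1{\zeta(d)^2}\iint G,
\]
where $a$ and $b$ run over the primitive points of $Y$.

The cylinder $\R_{>0}\times(z+\cB)$ is mapped into itself by multiplication by any $t\in(0,1]$. So a primitive point $a$ in the cylinder is the first point of $Y$ there, unless a primitive point $b$ in the cylinder has a smaller first coordinate. Let $A\subset\cB$ be a Borel set, and put $\xi_0=\zeta(d)/\sigma$. Count the points $a\in(0,\xi_0)\times(z+A)$ and subtract the number of such pairs $(a,b)$. This gives
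\[
P(z,A)\geq\int_0^{\xi_0}\frac{\sigma\lambda(A)}{\zeta(d)}\Bigl(1-\frac{\sigma\xi}{\zeta(d)}\Bigr)\,d\xi=\tfrac12\lambda(A).\qedhere
\]
\end{proof}

\section{Wave fronts from a point source}\label{secFronts}

\subsection{The linearized dynamics}

Write $\omega_j,v_j,c_j,\tau_j$ for the data of $T^jx$. The $j$th flight goes from collision $j$ to collision $j+1$. Put
\begin{equation}
R_j=I-2\omega_j\omega_j\tp,\qquad w_j=-(\omega_j+c_jv_{j-1}),\qquad S_j=c_jI+\frac{w_jw_j\tp}{c_j} .
\end{equation}
Then $v_j=R_jv_{j-1}$. The impact parameter $w_j$ lies in $v_{j-1}^\perp$, and $|w_j|^2=1-c_j^2$. The vector $R_jw_j=\omega_j-c_jv_j$ is the projection of $\omega_j$ to $v_j^\perp$, that is, the exit parameter. The matrix $S_j$ acts on $\R^d$, satisfies $c_jI\leq S_j\leq c_j^{-1}I$, and restricts to \eqref{Sdef} on $v_{j-1}^\perp$.

Consider a smooth family of orbits, and denote the derivative in the parameter by a dot. Let $y_j$ be the projection of $\rho\dot\omega_j$ to $v_{j-1}^\perp$. Since $\dot\omega_j\perp\omega_j$,
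\begin{equation}\label{omegadot}
\rho\dot\omega_j=y_j+\frac{\omega_j\cdot y_j}{c_j}\,v_{j-1},\qquad\text{and so}\qquad|\dot\omega_j|\leq\frac{|y_j|}{\rho c_j}.
\end{equation}
Differentiating the reflection law and the free flight gives the usual equations
\begin{equation}\label{jacobi}
\dot v_j=R_j\Bigl(\dot v_{j-1}+\frac2\rho S_jy_j\Bigr),\qquad y_{j+1}=R_jy_j+\tau_j\dot v_j .
\end{equation}

Now fix $\cC$ and $\omega_0$, and regard the orbit as a function of the projection $p$ of $v_0$ to $\omega_0^\perp$. Then
\[
\dot v_0=N_0\dot p,\qquad y_1=\tau_0\dot v_0,\qquad\text{where }N_0=I-c_0^{-1}\omega_0p\tp .
\]
Define symmetric $d\times d$ matrices by $B_1=\tau_0^{-1}I$ and
\begin{equation}\label{AB}
A_j=S_j+\frac\rho2\bigl(B_j+\tau_j^{-1}I\bigr),\qquad
B_{j+1}=\frac1{\tau_j}R_j\Bigl(I-\frac\rho{2\tau_j}A_j^{-1}\Bigr)R_j .
\end{equation}
By induction, $A_j$ and $B_j$ preserve $v_{j-1}^\perp$, and
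\begin{equation}\label{ABbounds}
0\leq B_j\leq\tau_{j-1}^{-1}I,\qquad A_j\geq\Bigl(c_j+\frac\rho{2\tau_j}\Bigr)I .
\end{equation}
By \eqref{jacobi} and another induction,
\begin{equation}\label{yrec}
\dot v_{j-1}=B_jy_j,\qquad y_{j+1}=\frac{2\tau_j}\rho R_jA_jy_j .
\end{equation}
Put $N_j=R_jA_j$ for $j\geq1$, and $M_n=N_{n-1}\cdots N_1N_0$. Then
\begin{equation}\label{deriv}
y_n=\tau_0\prod_{j=1}^{n-1}\frac{2\tau_j}\rho\cdot M_n\dot p,\qquad
\dot v_n=\frac2\rho R_n\Bigl(S_n+\frac\rho2B_n\Bigr)y_n .
\end{equation}

Fix $1\leq k\leq d-1$. Choose $x$ according to $\nu$, and then a $k$-dimensional subspace $V\subset\omega_0^\perp$ uniformly at random. We write $\E$ also for the resulting expectation, and put
\[
V_j=M_jV\subset v_{j-1}^\perp .
\]

\begin{lem}\label{formula}
For fixed $\rho$,
\[
\sum_{i=1}^k\int\chi_i\,d\nu=k\int\log\frac{2\tau}\rho\,d\nu+\lim_{n\to\infty}\frac1n\sum_{j=1}^n\E\log J(A_j,V_j).
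\]
\end{lem}

\begin{proof}
By Lemma \ref{basic}, $\log c$ and $\log\tau$ are integrable. So Oseledets' theorem applies to the cocycle \eqref{jacobi} on the pairs $(y_j,\dot v_{j-1})$. This cocycle has the same exponents as the derivative of $T$, because the change of coordinates and its inverse are bounded by a constant, depending on $\rho$, times a power of $1/c$. It is symplectic, so the vectors with nonpositive exponent form a space of dimension at least $d-1$.

The variations that come from $\dot p$ form a space of dimension $d-1$. They satisfy $|y_{j+1}|\geq(1+2\tau_jc_j/\rho)|y_j|$, so by Birkhoff's theorem every nonzero one has a positive exponent. The two spaces are therefore complementary. Consequently, for almost every $V$, the $k$-volume of the variations with $\dot p\in V$ grows at the rate $\chi_1+\dots+\chi_k$. As $|\dot v_{n-1}|\leq|y_n|/\tau_{n-1}$, this volume may be measured in $y_n$ alone.

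By \eqref{deriv} and \eqref{ABbounds}, its logarithm is bounded in absolute value by a Birkhoff sum of a constant multiple of $1+|\log c|+|\log\tau|$. After division by $n$ it is thus uniformly integrable, and we may take expectations in \eqref{deriv}.
\end{proof}

The matrix $A_j$ is close to $S_j$. Indeed, with $e_j=\rho c_j^{-1}(\tau_{j-1}^{-1}+\tau_j^{-1})$, we have
\begin{equation}\label{AS}
\|A_jS_j^{-1}-I\|\leq e_j,\qquad\|S_jA_j^{-1}-I\|\leq e_j,\qquad\E e_j^{1/4}\ll\rho^{1/4},
\end{equation}
uniformly in $j\geq1$. The last bound follows from Lemma \ref{basic} and the Cauchy--Schwarz inequality.

\subsection{Good orbit segments}

Let $0<\delta<\frac12$ and $n\geq1$. We call $x$ \emph{$(\delta,n)$-good} if the following hold.
\begin{enumerate}
\item[(G1)] $\prod_{i=j}^nc_i\geq\delta^{n-j+1}$ for $0\leq j\leq n$.
\item[(G2)] $\prod_{i=j}^{n-1}\min(1,\tau_i)\geq\delta^{n-j}$ for $0\leq j<n$.
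\item[(G3)] For $0\leq j<n$, the $j$th flight has distance at least $\rho(1+\delta^{n-j})$ from all centres other than those of the two scatterers it connects.
\end{enumerate}

\begin{lem}\label{good}
The probability that $x$ is not $(\delta,n)$-good is $O(1/\log(1/\delta))$, uniformly in $n$ and $\rho$.
\end{lem}

\begin{proof}
The functions $\log(1/c)$ and $\log^+(1/\tau)$ have uniformly bounded integrals. The maximal ergodic inequality for $T^{-1}$, with the invariance of $\nu$, therefore gives the stated bound for the failure of (G1) and (G2). By Lemma \ref{basic}(iii), (G3) fails with probability $O(\sum_{m\geq1}\delta^m)$.
\end{proof}

\subsection{Plaques}

Keep $\cC$, $\omega_0$ and $n$ fixed. Let $\Omega$ be the open set of $p$ for which the orbit up to collision $n$ has no tangency and never touches two scatterers at once. By \eqref{deriv}, the map $p\mapsto v_n$ is a local diffeomorphism on $\Omega$. A star will mark values at a point $p^*$.

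\begin{prop}\label{plaque}
Given $\delta$, the following holds for all sufficiently small $\eta$ and $\rho$, and for all $n\geq1$. Let $U\subset\Sp$ be open and geodesically convex, of diameter at most $\eta$. Let $p^*$ be $(\delta,n)$-good, with $v_n^*\in U$. Then $p^*$ has an open neighbourhood $\cW\subset\Omega$ that is mapped diffeomorphically onto $U$ by $v_n$. The orbits from $\cW$ hit the same first $n$ scatterers, and on $\cW$ we have:
\begin{enumerate}
\item[(i)] $c_n\geq\delta/2$ and $|\omega_n-\omega_n^*|=O_\delta(\eta)$;
\item[(ii)] $M_n=(I+O_\delta(\rho))M_n^*$;
\item[(iii)] the Jacobian of $p\mapsto v_n$ is $1+O_\delta(\eta+\rho)$ times its value at $p^*$.
\end{enumerate}
The implied constants do not depend on $n$, $\cC$ or $\omega_0$.
\end{prop}

We call $\cW$ a \emph{plaque}. It is the image of a continuous section of a local diffeomorphism over a connected set. Hence two plaques over the same $U$ are equal or disjoint.

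\begin{proof}
Let $\cK$ be the set of $p$ whose orbit hits the same first $n$ scatterers as that of $p^*$, and for which
\begin{itemize}
\item $c_j\geq\frac12c_j^*$ for $j\leq n$, and $\tau_j\geq\frac12\tau_j^*$ for $j<n$;
\item (G3) holds with $\frac12\delta^{n-j}$ in place of $\delta^{n-j}$.
\end{itemize}
A limit of such orbits is a broken line that obeys the reflection law and the same inequalities. So $\cK$ is a compact subset of $\Omega$.

For a quantity $X$ attached to the index $j$, we write $m=n-j$, and $X\prec\rho^a$ if $|X|\leq D^{m+1}\rho^a$. Here $D$ depends only on $\delta$ and $d$, and will be enlarged finitely many times. By (G1) and (G2), on $\cK$ we have
\begin{equation}\label{products}
\prod_{i=j}^nc_i^{-1}\prec1,\qquad\prod_{i=\max(j-1,0)}^{n-1}\max(1,\tau_i^{-1})\prec1 .
\end{equation}

\emph{Step 1: backward contraction.} Consider a path in $\cK$ along which $|\dot v_n|=1$. By \eqref{ABbounds}, \eqref{yrec} and \eqref{deriv},
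\[
|y_n|\leq\frac\rho{2c_n},\qquad|y_j|\leq\frac\rho{2\tau_jc_j}|y_{j+1}| .
\]
Hence $y_j\prec\rho^{m+1}$ for $1\leq j\leq n$. We now use \eqref{omegadot}, $\dot\omega_0=0$, and the inequalities
\[
|\dot v_j|\leq\frac{|y_{j+1}|}{\tau_j},\qquad|\dot\tau_j|\leq\rho(|\dot\omega_j|+|\dot\omega_{j+1}|),\qquad|\dot c_j|\leq|\dot v_j|+|\dot\omega_j| ,
\]
the first two of which hold for $j<n$. They give
\begin{equation}\label{contraction}
\dot\omega_j,\ \dot v_j,\ \dot c_j\prec\rho^m\quad(0\leq j\leq n),\qquad\dot\tau_j\prec\rho^m\quad(0\leq j<n).
\end{equation}

\emph{Step 2: construction of $\cW$.} Join $v_n^*$ to a point of $U$ by a geodesic, and lift this geodesic to $\Omega$, starting at $p^*$. Take $\rho\leq\delta/D$ and $\eta\leq\delta/(4D)$, with $D$ as in \eqref{contraction}. As long as the lift stays in $\cK$, the quantities in \eqref{contraction} change by at most
\[
\eta D^{m+1}\rho^m\leq\tfrac14\delta^{m+1}.
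\]
The endpoints of the $j$th flight therefore move by at most $\frac14\rho\delta^m$. Since $c_j^*\geq\delta^{m+1}$ and $\tau_j^*\geq\delta^m$, all the inequalities defining $\cK$ remain strict. The lift thus stays in the compact set $\cK$ and exists along the whole geodesic. Its endpoint depends smoothly on the endpoint of the geodesic. This gives a smooth section over $U$, whose image is $\cW$. Assertion (i) follows from \eqref{contraction}.

\emph{Step 3: the matrices.} By \eqref{products} and \eqref{contraction}, we have $\dot R_j,\dot S_j\prec\rho^m$ for $1\leq j<n$, and $\dot N_0\prec\rho^n$. By \eqref{AB},
\[
A_j=S_j+\frac\rho2\Bigl(\frac1{\tau_{j-1}}+\frac1{\tau_j}\Bigr)I-\frac{\rho^2}{4\tau_{j-1}^2}R_{j-1}A_{j-1}^{-1}R_{j-1},
\]
where the last term is absent if $j=1$. Differentiate this, and use the bound $\|\frac\rho{2\tau_{j-1}}A_{j-1}^{-1}\|\leq1$ from \eqref{ABbounds}. For $1\leq j<n$ we obtain
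\[
\|\dot A_j\|\leq\|\dot A_{j-1}\|+D^{m+1}\rho^m ,
\]
again without the first term on the right if $j=1$. Summing a geometric series gives $\dot A_j\prec\rho^m$, once $\rho$ is small. Next, for $1\leq i<n$,
\[
\|N_i^{-1}\|\leq c_i^{-1},\qquad\|N_i\|\leq2c_i^{-1}\max(1,\tau_{i-1}^{-1})\max(1,\tau_i^{-1}),
\]
while $\|N_0^{\pm1}\|\leq2/c_0$. By \eqref{products}, the matrix $G_j=N_{n-1}\cdots N_{j+1}$ satisfies $\|G_j\|\,\|G_j^{-1}\|\prec1$, and $\dot N_jN_j^{-1}\prec\rho^m$. Hence
\begin{equation}
\|\dot M_nM_n^{-1}\|=\biggl\|\sum_{j=0}^{n-1}G_j\dot N_jN_j^{-1}G_j^{-1}\biggr\|\leq\sum_{m\geq1}D^{m+1}\rho^m=O_\delta(\rho).
\end{equation}
Integration along the lifted geodesic proves (ii).

\emph{Step 4: the Jacobian.} By \eqref{deriv}, the Jacobian of $p\mapsto v_n$ is a constant times
\[
(\tau_0\cdots\tau_{n-1})^{d-1}\;J(M_n,\omega_0^\perp)\;J\bigl(S_n+\tfrac\rho2B_n,\,v_{n-1}^\perp\bigr).
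\]
The first factor varies by a factor $1+O_\delta(\rho)$, because $\sum_{j<n}|\dot\tau_j|/\tau_j=O_\delta(\rho)$. The same is true of the second, by (ii). The third equals $c_n^{d-3}(1+O_\delta(\rho))$, and $c_n\geq\delta/2$ varies by $O_\delta(\eta)$. This proves (iii).
\end{proof}

\section{Properties of the limit constants}\label{secConst}

\subsection{Regeneration}

Let $\cF_k$ be the space of bounded continuous functions $f$ on $\cB\times\Gr_k$ such that $f(Ow,OV)=f(w,V)$ for all $O\in\mathrm O(d-1)$. Define
\begin{equation}
\Pi f(z,V)=\int_\cB f(w,S(z)V)\,P(z,dw).
\end{equation}
By equivariance and Corollary \ref{onestep}, $\Pi$ maps $\cF_k$ to itself.

By Lemma \ref{doeblin} we can write $P=\frac12\lambda+\frac12Q$. The Markov kernel $Q$ is equivariant and weakly continuous, and it preserves $\lambda$. Let $\Pi'$ be defined like $\Pi$, with $Q$ in place of $P$. Since $\mathrm O(d-1)$ is transitive on $\Gr_k$, the number $\bar f=\int f(w,V)\,d\lambda(w)$ does not depend on $V$. Thus $\Pi f=\frac12\bar f+\frac12\Pi'f$, and iteration gives
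\begin{equation}\label{mixing}
\|\Pi^rf-\mu(f)\|_\infty\leq2^{1-r}\|f\|_\infty,\qquad\text{where }\mu(f)=\sum_{r\geq0}2^{-r-1}\,\overline{(\Pi')^rf}.
\end{equation}

Let $W_1',W_2',\dots$ be the chain with kernel $Q$ and initial law $\lambda$. Put $g_r=S(W_r')\cdots S(W_1')$, with $g_0=I$. Then
\[
\overline{(\Pi')^rf}=\E f(W'_{r+1},g_rV).
\]
So $\mu$ is integration against a probability measure whose first marginal is $\lambda$.

We apply this to $\ell(w,V)=\log J(S(w),V)$. This function is unbounded, but $|\ell|\leq k\log(1/c(w))$. Its truncation $\ell_t$ at the levels $\pm t$ lies in $\cF_k$, and
\begin{equation}\label{trunc}
\int_\cB\sup_V|\ell-\ell_t|(w,V)\,d\lambda(w)\to0\qquad(t\to\infty).
\end{equation}
The logarithm in \eqref{gammadef} is the sum of the terms $\ell(W_j,S(W_{j-1})\cdots S(W_1)V)$, and each $W_j$ has law $\lambda$. By \eqref{mixing} and \eqref{trunc}, the limit \eqref{gammadef} exists and equals $\mu(\ell)$. Put $a_r(k)=\E\log J(g_r,V)$, which is $O(r)$. Then
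\begin{equation}\label{series}
\gamma_1+\dots+\gamma_k=\mu(\ell)=\sum_{r\geq0}2^{-r-1}\bigl(a_{r+1}(k)-a_r(k)\bigr)=\sum_{r\geq1}2^{-r-1}a_r(k).
\end{equation}

\subsection{The gaps}

The law of $g_r$ is invariant under conjugation by $\mathrm O(d-1)$. The use of such an invariance to compute exponents goes back at least to Newman \cite{Newman}. The angular average in the next proof is classical; see for example \cite{AB}.

\begin{lem}\label{concave}
For $1\leq k\leq d-2$ we have $2a_r(k)-a_r(k-1)-a_r(k+1)\geq0$, where $a_r(0)=0$. The inequality is strict for $r=1$.
\end{lem}

\begin{proof}
By the invariance, $a_r(k)$ does not depend on $V\in\Gr_k$. Fix subspaces $V^-\subset V^+$ of dimensions $k-1$ and $k+1$. Let $s_1,s_2$ be the singular values of the map $\hat g:V^+/V^-\to g_rV^+/g_rV^-$ induced by $g_r$. For a unit vector $e\in V^+$ orthogonal to $V^-$,
\[
J(g_r,V^-+\R e)=J(g_r,V^-)\,|\hat ge|,\qquad J(g_r,V^+)=J(g_r,V^-)\,s_1s_2 .
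\]
The average of $\log|\hat ge|$ over the circle of such $e$ is $\log\frac{s_1+s_2}2$. Therefore
\begin{equation}\label{second}
2a_r(k)-a_r(k-1)-a_r(k+1)=2\,\E\log\frac{s_1+s_2}{2\sqrt{s_1s_2}}\geq0 .
\end{equation}
Suppose $r=1$ and $W_1'=w$ is a nonzero vector of $V^+$ orthogonal to $V^-$. Then the singular values are $1/c(w)$ and $c(w)$. By continuity they differ on an open set of $w$, so the inequality is strict.
\end{proof}

\begin{proof}[Proof of Proposition \ref{constants}]
The existence of the limit was shown above. We have $S(w)^2=c^2I+c^{-2}(1+c^2)ww\tp$. Taking the determinant of the upper left $k\times k$ block, we see that $a_1(k)$ is the integral in \eqref{gammastar}. In the Poisson model $\Pi f=\bar f$, so $\mu(\ell)=\bar\ell=a_1(k)$ and $\gamma_k=\gamma_k^*$. Lemma \ref{concave} now gives $\gamma_k^*>\gamma_{k+1}^*$.

In the periodic model, take second differences in $k$ in \eqref{series}. All terms are nonnegative by Lemma \ref{concave}, and the term $r=1$ is $\frac14(\gamma_k^*-\gamma_{k+1}^*)$. This proves \eqref{gap}.
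\end{proof}

\section{Proof of the limit theorems}\label{secProofs}

\subsection{A Markov property that is uniform in time}

A function $f\in\cF_k$ can be evaluated at $(w_n,V_n)$ by means of any isometry $v_{n-1}^\perp\to\R^{d-1}$. The value does not depend on the isometry.

\begin{prop}\label{markov}
For every $f\in\cF_k$,
\[
\lim_{\rho\to0}\ \sup_{n\geq1}\ \bigl|\E f(w_{n+1},V_{n+1})-\E\,\Pi f(w_n,V_n)\bigr|=0 .
\]
\end{prop}

\begin{proof}
Each $|w_n|$ is distributed as $|w|$ under $\lambda$, and $\lambda P=\lambda$. We may therefore multiply $f$ by a radial cutoff, and assume that $f$ has compact support and $|f|\leq1$. Since $V_{n+1}=R_nA_nV_n$, \eqref{AS} allows us to replace $V_{n+1}$ by $V_n'=R_nS_nV_n$, with an error that tends to zero uniformly in $n$. Put
\[
g(z,V)=\int_\cB f(w,V)\,P(z,dw),\qquad z_n=R_nw_n .
\]
Then $g\in\cF_k$ and $\Pi f(w_n,V_n)=g(z_n,V_n')$. We have to show that the mean of
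\begin{equation}
\Delta=f(w_{n+1},V_n')-g(z_n,V_n')
\end{equation}
tends to zero uniformly in $n$.

Let $\theta>0$. We make the following choices, in this order.

First, by Lemma \ref{good}, choose $\delta$ so that $x$ is $(\delta,n)$-good with probability at least $1-\theta$, for all $n$ and all small $\rho$.

Second, cover the compact set $\{|z|^2\leq1-\delta^2\}\times\Gr_k$ by finitely many open neighbourhoods $\mathcal O_\alpha$ of points $(\hat z_\alpha,\hat V_\alpha)$. We require that on $\mathcal O_\alpha$
\begin{equation}\label{cover}
|z-\hat z_\alpha|\leq\epsilon_\alpha,\qquad\|f(\cdot,V)-f(\cdot,\hat V_\alpha)\|_\infty\leq\theta,\qquad|g(z,V)-g(\hat z_\alpha,\hat V_\alpha)|\leq\theta .
\end{equation}
Here $\epsilon_\alpha$ is the number given by Proposition \ref{equi} for $\hat z_\alpha$, $\theta$ and $h(\xi,w)=f(w,\hat V_\alpha)$.

Third, let $\eta$ be small in terms of $\delta$, $\theta$ and a Lebesgue number of this cover. Divide $\Sp$, up to a null set, into finitely many open geodesically convex cells $U$ of diameter at most $\eta$. For example, project a fine grid on the boundary of a cube. Give each cell a frame $K$ with Lipschitz constant $O(1)$.

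Call a configuration \emph{typical} if \eqref{equieq} holds for all these cells and all $\alpha$. By Proposition \ref{equi} and the invariance of $\nu$, the configuration seen from the $n$th scatterer is typical with probability $1-o(1)$ as $\rho\to0$, uniformly in $n$.

Now condition on $\cC$, $\omega_0$ and $V$. Then $p$ is uniform in the unit ball of $\omega_0^\perp$. Consider the points $p^*$ that are $(\delta,n)$-good, have $v_n^*$ in a cell, and see a typical configuration from the $n$th scatterer. The plaques through these points form a countable family of disjoint open sets. Let $\cW$ be one of them, lying over the cell $U$.

The $n$th scatterer is the same throughout $\cW$. By Proposition \ref{plaque}(i), the vectors $v_n$, $\omega_n$ and $v_{n-1}=R_nv_n$, and hence also $z_n$, $R_n$ and $S_n$, vary by $O_\delta(\eta)$ on $\cW$. By Proposition \ref{plaque}(ii), the subspace $V_n=M_nV$ varies by $O_\delta(\rho)$. So for small $\rho$ the pair
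\[
\bigl(K(v_n)z_n,\ K(v_n)V_n'\bigr)
\]
stays in a single $\mathcal O_\alpha$ on all of $\cW$.

Use $v=v_n\in U$ as the coordinate on $\cW$, and put $z'(v)=K(v)z_n$. Then $K(v)w_{n+1}$ is the second component of $\pi_\rho(v,z'(v))$, formed with the configuration seen from the $n$th scatterer. By \eqref{cover} and \eqref{equieq}, the average of $\Delta$ with respect to $dv$ is at most $6\theta$ in absolute value. By Proposition \ref{plaque}(iii), the average over $\cW$ with respect to $dp$ differs from this by $O_\delta(\eta+\rho)$. For small $\rho$ it is thus at most $7\theta$ in absolute value.

Sum over the plaques, use $|\Delta|\leq2$ on their complement, and integrate over $\cC$, $\omega_0$ and $V$. We obtain $|\E\Delta|\leq9\theta+o(1)$, uniformly in $n$. As $\theta$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

Let $f\in\cF_k$ and $r\geq1$. Apply Proposition \ref{markov} to $f,\Pi f,\dots,\Pi^{r-1}f$, and then use \eqref{mixing}. This gives
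\[
\limsup_{\rho\to0}\ \sup_{n>r}\ |\E f(w_n,V_n)-\mu(f)|\leq2^{1-r}\|f\|_\infty .
\]
Since $r$ is arbitrary,
\begin{equation}\label{final}
\lim_{\rho\to0}\ \limsup_{n\to\infty}\ |\E f(w_n,V_n)-\mu(f)|=0 .
\end{equation}
By \eqref{trunc} and the known law of $|w_n|$, relation \eqref{final} also holds for $f=\ell$. By \eqref{AS},
\[
\E\bigl|\log J(A_n,V_n)-\ell(w_n,V_n)\bigr|\leq k\,\E\log(1+e_n)\ll\rho^{1/4},
\]
uniformly in $n$. Lemma \ref{formula} and \eqref{series} now give
\[
\sum_{i=1}^k\int\chi_i\,d\nu=k\int\log\frac{2\tau}\rho\,d\nu+\gamma_1+\dots+\gamma_k+o(1).
\]
Take differences in $k$ and insert \eqref{logtau}. \qed

\subsection{Proofs for Section 1}

In the periodic model the exponents are constant almost everywhere. By Theorem \ref{general}, the expansion in Theorem \ref{main} holds with
\begin{equation}
\kappa_k=\log2+\int_\cB\E\log\xi(z)\,d\lambda(z)+\gamma_k .
\end{equation}
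These numbers are defined in terms of a Haar-random lattice, so they do not depend on $\cL$. They decrease strictly by \eqref{gap}. For $d=3$ the quantity $c(w)^2$ is uniform on $(0,1)$, and \eqref{second} gives
\[
\gamma_1^*-\gamma_2^*=2\int_0^1\log\frac{1+t}{2\sqrt t}\,dt=2\log2-1 .
\]
This completes the proof of Theorem \ref{main}, and its corollary follows at once.

In the Poisson model $\xi(z)$ is exponential with mean $1/\sigma$, so $\E\log\xi(z)=-\log\sigma-C_{\mathrm E}$. Theorem \ref{poisson} follows from Theorem \ref{general}, Proposition \ref{constants} and Lemma \ref{concave}. \qed

\section*{Index of notations}

\begin{center}\footnotesize
\begin{tabular}{lll}
$A_j$, $B_j$ & normalized expansion and curvature of the front & \eqref{AB}\\
$\cB$, $\sigma$, $\lambda$ & unit ball in $\R^{d-1}$, its volume, uniform measure & \S1.2\\
$\cC$, $\PP$ & the other centres, and their law & \S2.1\\
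$c_j$, $\tau_j$, $w_j$ & cosine of the collision angle, free path, impact parameter & \S4.1\\
$J(g,V)$ & volume expansion of $g$ on $V$ & \S2.2\\
$M_n$, $V_n$ & normalized derivative, transported subspace & \S4.1\\
$P$, $\Pi$ & limiting kernel, and its action on $\cB\times\Gr_k$ & \S2.2, \S5.1\\
$S(w)$ & scattering matrix & \eqref{Sdef}\\
$Y$, $Y_\rho(v)$ & limiting and rescaled configurations & \S2.2, \S3.1\\
$\gamma_k$, $\gamma_k^*$ & limiting exponents, and their Poisson values & \eqref{gammadef}, \eqref{gammastar}
\end{tabular}
\end{center}

\end{document}
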